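# Orbital integrals on moduli of bundles over local fields

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $\mathfrak M$ be the stack of $G$-bundles on a curve of genus at least two over a local field of characteristic zero, with $G$ split semisimple. Braverman and Kazhdan made a three-part conjecture on the orbital integrals of Schwartz $\kappa$-densities on $\mathfrak M$. We prove two parts for every $G$: these integrals converge and are smooth on the very stable locus when $\operatorname{Re}\kappa\ge 1/2$, and they are square-integrable when $\kappa=1/2$. The remaining part predicts continuity on the stable locus. We prove it for $\mathrm{SL}_2$ and $\mathrm{PGL}_2$, and disprove it for $\mathrm{PGL}_n$, $n\ge3$. The main estimate is a count of parameters for bundles over rings of truncated power series.

**Keywords.** moduli of bundles - jet spaces - p-adic integration - Schwartz spaces - analytic Langlands correspondence

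## Introduction

This paper concerns integrals attached to the stack $\mathfrak M$ of $G$-bundles on a curve $X$ over a local field $F$. Throughout, $F$ has characteristic zero, $G$ is split, connected and semisimple, and $X$ is smooth, projective and geometrically connected, of genus $g\ge2$.

An example shows what is at stake. Take $G=\mathrm{PGL}_2$ and $F$ non-archimedean, with uniformiser $\varpi$ and residue field $\mathbb F_q$. Suppose that $X$ has good reduction, and let $V$ be an integral rank two bundle with very stable reduction $\bar V$. The orbital integral at $V$ is a weighted sum over other integral models of $V$. A line subbundle $\bar L\subset\bar V$ with $\deg\mathcal Hom(\bar L,\bar V/\bar L)=d$ has $q^{(\ell-1)(d+1-g)}$ lifts $L$ modulo $\varpi^\ell$. Each lift gives a model $L+\varpi^\ell V$, of weight $q^{-2\kappa d\ell}$. These models contribute
$$\sum_{\ell\ge1}q^{(\ell-1)(d+1-g)-2\kappa d\ell}.$$
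The series converges for all $d\ge1$ exactly when $\operatorname{Re}\kappa\ge1/2$.

Does this threshold survive when all models and all groups are allowed? And how does the sum vary with $V$?

### Schwartz densities on moduli of bundles

**The conjecture.** The analytic Langlands correspondence [EFK] uses the Hilbert space of half-densities on the stable locus $\mathfrak M^{\rm st}$. There is also a Schwartz space $\mathcal S_\kappa(\mathfrak M)$ of $\kappa$-densities on the whole stack [GK, BK]. Integrating $\varphi\in\mathcal S_\kappa(\mathfrak M)$ along orbits should give a $\kappa$-density $\iota_\kappa\varphi$ on $\mathfrak M^{\rm st}(F)$. Since the orbits are not closed, convergence is unclear.

Let $\mathfrak M^{\rm vs}\subset\mathfrak M^{\rm st}$ be the locus of *very stable* bundles, that is, those without non-zero nilpotent Higgs fields. Braverman and Kazhdan [BK, Conj. 3.5] predict the following.

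1. For $\operatorname{Re}\kappa\ge1/2$, the integral $\iota_\kappa\varphi$ converges absolutely and is smooth on $\mathfrak M^{\rm vs}(F)$.
2. For $\kappa\ge1/2$, it extends continuously to $\mathfrak M^{\rm st}(F)$.
3. The half-density $\iota_{1/2}\varphi$ is square-integrable.

In their terms, (1) and (3) say that $\mathfrak M$ is $\kappa$-*nice* and *excellent*. These terms also include a finiteness property, $\kappa$-*boundedness*, which they state separately [BK, Claim 3.3].

**Earlier results.** Braverman, Kazhdan and Polishchuk proved (1) for rank two bundles with fixed determinant, along with $\kappa$-boundedness when $F$ is non-archimedean [BKP]. Towards (2), Kazhdan and Polishchuk showed that $\iota_\kappa\varphi$ is bounded in rank two and odd degree, for curves of genus two and non-hyperelliptic curves of genus three [KP1]. They also proved the analogue of (3) for parabolic $\mathrm{PGL}_2$-bundles on $\mathbb P^1$ [KP2].

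**Counts over truncated power series.** Our method is in the spirit of Vernet's thesis [Ver, Ch. 2–3]. There, jets on moduli of quiver representations are treated as objects over $k[t]/(t^N)$. These objects still have homological dimension one, so their counts are governed by an Euler form. Following Mustață [Mus] and Aizenbud–Avni [AA], the counts are then related to singularities and p-adic volumes.

We make a similar count for the diagonal of $\mathfrak M$. It is governed by the Riemann–Roch formula for sections of a bundle of Schubert varieties.

### Main results

**Square-integrability.** In Section 2, we carry out the count and prove part (3).

**Theorem 1.** *For every $\varphi\in\mathcal S_{1/2}(\mathfrak M)$, the half-density $\iota_{1/2}\varphi$ is square-integrable.*

**Very stable bundles.** In Section 3, we show that a compactification of the orbits is locally trivial over $\mathfrak M^{\rm vs}$. This gives part (1).

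**Theorem 2.** *Let $\operatorname{Re}\kappa\ge1/2$ and $\varphi\in\mathcal S_\kappa(\mathfrak M)$. Then $\iota_\kappa\varphi$ converges absolutely at every very stable bundle and is smooth on $\mathfrak M^{\rm vs}(F)$.*

**Proposition 3.** *Let $F$ be non-archimedean. There is a quasi-compact open substack $\mathfrak U_0\subset\mathfrak M$ such that $\mathcal S_\kappa(\mathfrak U_0)\to\mathcal S_\kappa(\mathfrak M)$ is bijective whenever $\operatorname{Re}\kappa\ge1/2$. In other words, $\mathfrak M$ is $\kappa$-bounded for these $\kappa$.*

**Stable bundles.** In Section 4, we find that the truth of part (2) depends on the group.

**Theorem 4.** *Let $G$ be $\mathrm{SL}_2$ or $\mathrm{PGL}_2$ and $\operatorname{Re}\kappa\ge1/2$. Then every $\iota_\kappa\varphi$ converges absolutely and is continuous on $\mathfrak M^{\rm st}(F)$.*

**Theorem 5.** *Let $G=\mathrm{PGL}_n$ and $X(F)\ne\emptyset$. Set $k=\lfloor n-(n-1)/g\rfloor$. If $1/2\le\kappa\le(k-1)/2$, then some $\iota_\kappa\varphi$ is unbounded near a stable bundle. In particular, part (2) fails at $\kappa=1/2$ for all $n\ge3$, and at any given $\kappa\ge1/2$ once $n\ge4\kappa+2$.*

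We do not treat local fields of positive characteristic. Over $\mathbb R$ and $\mathbb C$, we neither prove nor use $\kappa$-boundedness.

### Preliminaries and notations

Section 1 gathers the background. We write $|\cdot|$ for the normalised absolute value of $F$. When $F$ is non-archimedean, smooth functions are the locally constant ones.

## 1. Preliminaries

In this section, we express orbital integrals through volume forms. We then recall some facts on Schubert varieties and on bundles over power series.

### 1.1. Charts and orbital integrals

The stack $\mathfrak M$ is smooth, with affine diagonal. Its canonical bundle $\omega$ has fibre $\det R\Gamma(X,\operatorname{ad}E)$ at $E$. The substacks $\mathfrak M^{\rm vs}\subset\mathfrak M^{\rm st}$ are open, dense and Deligne–Mumford [BK, §3].

A *chart* is a smooth morphism $\pi:S\to\mathfrak M$ from a smooth variety. Let $T_\pi$ be its relative tangent bundle and $\omega_\pi=\det T_\pi^\vee$. A $\kappa$-*density on the chart* is a smooth, compactly supported section $\varphi$ of $|\omega_\pi|\otimes|\pi^*\omega|^\kappa$ on $S(F)$. Its orbital integral at $E\in\mathfrak M^{\rm st}(F)$ is
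$$\iota_\kappa\varphi(E)=\int_{(S\times_{\mathfrak M}E)(F)}\varphi\ \in|\omega_E|^\kappa .$$

A quasi-compact open substack is a quotient $[S/\mathrm{GL}_N]$. Its Schwartz space consists of the $\mathrm{GL}_N(F)$-coinvariants of the $\kappa$-densities on $S$, and $\mathcal S_\kappa(\mathfrak M)$ is the direct limit of these spaces [BK, §2].

Smoothness and continuity on $\mathfrak M^{\rm st}(F)$ are tested on étale charts. In integrals over $\mathfrak M^{\rm st}(F)$, a bundle $E$ has weight $1/\sharp\operatorname{Aut}(E)$. Passing to the coarse moduli space only adds up a bounded number of $F$-forms.

We work with two charts $\pi:S\to\mathfrak M$ and $\pi':S'\to\mathfrak M$. Using partitions of unity, we assume that both are affine and that there are generators
$$\eta\text{ of }\omega_S,\qquad\eta'\text{ of }\omega_{\pi'},\qquad\sigma\text{ of }\pi^*\omega,\qquad\sigma'\text{ of }\pi'^*\omega.$$
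The smooth affine variety $I=S\times_{\mathfrak M}S'$ carries a volume form and an invertible function:
$$\beta=\eta\wedge\eta',\qquad\theta=\sigma'/\sigma.$$
If $S$ is étale over $\mathfrak M^{\rm st}$ and $\varphi'=f'|\eta'||\sigma'|^\kappa$, then for $y\in S(F)$
$$\iota_\kappa\varphi'(y)=|\sigma|^\kappa\int_{I_y(F)}f'\,|\theta|^\kappa\,|\beta/\eta|.\tag{1.1}$$
For arbitrary charts, take non-negative half-densities $\varphi=f|\eta/\sigma||\sigma|^{1/2}$ and $\varphi'=f'|\eta'||\sigma'|^{1/2}$. Fubini's theorem gives
$$\int_{\mathfrak M^{\rm st}(F)}\iota_{1/2}\varphi\cdot\iota_{1/2}\varphi'=\int_{I(F)}ff'\,|\theta|^{1/2}|\beta|.\tag{1.2}$$

### 1.2. Schubert varieties

Let $\mathrm{Gr}=G((t))/G[[t]]$, and let $\mathrm{Gr}^\lambda$ be the $G[[t]]$-orbit indexed by a dominant coweight $\lambda$. It has positive dimension when $\lambda\neq0$. Its closure $\mathrm{Gr}^{\le\lambda}$ is normal and Gorenstein, with canonical singularities, and its boundary has codimension at least two (see [Fal] and [BK, §5.2]).

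On $\mathrm{Gr}^{\le\lambda}$, the group $G[[t]]$ acts through a quotient $G(F[t]/(t^N))$. Fix an equivariant resolution $\rho:Z\to\mathrm{Gr}^{\le\lambda}$ which is an isomorphism over $\mathrm{Gr}^\lambda$.

A point of $\mathrm{Gr}^{\le\lambda}$ moves $L_0=\mathfrak g[[t]]$ to a lattice $L\supset t^NL_0$, for $N$ large. Let $\mathcal D$ be the equivariant line bundle with fibre $\det(L/t^NL_0)\otimes\det(L_0/t^NL_0)^{-1}$. The next lemma rests on a computation of Beilinson and Drinfeld [BD].

**Lemma 1.2.1.** *There is an equivariant map $\rho^*\mathcal D\to\omega_Z^{\otimes2}$ which is invertible over $\mathrm{Gr}^\lambda$.*

*Proof.* The tangent space of $\mathrm{Gr}^\lambda$ at $L$ is $L_0/(L\cap L_0)$. Both lattices are self-dual for the residue of the Killing form, so the cotangent space is $L/(L\cap L_0)$. Hence $\mathcal D$ is equivariantly isomorphic to the square of the canonical bundle on $\mathrm{Gr}^\lambda$. This extends to $\mathrm{Gr}^{\le\lambda}$ by normality. As the singularities are canonical, pluricanonical forms pull back to $Z$ without poles. ∎

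### 1.3. Modifications of bundles over power series

Let $K\supset F$ be a field and $\mathcal E$ a $G$-bundle on $X_{K[[t]]}$. A *modification* of $\mathcal E$ is a $G$-bundle $\mathcal E'$ on $X_{K[[t]]}$ with an isomorphism to $\mathcal E$ over $K((t))$.

Completing along $t=0$ turns $\mathcal E$ into a $G[[t]]$-torsor on $X_K$. It turns $\mathcal E'$ into a section $s$ of the associated $\mathrm{Gr}$-bundle. This section determines the modification, since poles along $t=0$ can be detected after completion. The construction is functorial in $K$, and works equally for $K[\varepsilon]=K[\varepsilon]/(\varepsilon^2)$.

The generic point of $X_K$ is sent to some orbit $\mathrm{Gr}^\lambda$. We set $\ell=\dim\mathrm{Gr}^\lambda$, so that $\ell=0$ only for the trivial modification.

Put $\mathfrak a=\operatorname{ad}\mathcal E$ and $\mathfrak a'=\operatorname{ad}\mathcal E'$. The *weight* $w$ of the modification is defined by $\det R\Gamma(\mathfrak a')=t^w\det R\Gamma(\mathfrak a)$. For any coherent $\mathfrak p\subset\mathfrak a\cap\mathfrak a'$ which equals $\mathfrak a$ away from $t=0$, we have
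$$w=\chi(\mathfrak a/\mathfrak p)-\chi(\mathfrak a'/\mathfrak p).\tag{1.3}$$

**Lemma 1.3.1.**

1. *We have $w=-\deg s^*\mathcal D$.*
2. *If $\mathcal E|_{t=0}$ is stable, then $w\ge0$.*
3. *Let $G=\mathrm{PGL}_n$. Suppose that $\mathcal E$ comes from a vector bundle $V$, and $\mathcal E'$ from $\ker(V\to\bar V/L)$, where $L$ is a subbundle of $\bar V=V/tV$. Then $w=2\deg\mathcal Hom(L,\bar V/L)$.*

*Proof.* For 1, take $\mathfrak p=t^N\mathfrak a$ in (1.3). The two quotients are vector bundles of the same rank on $X_K$.

For 2 and 3, take $\mathfrak p=\mathfrak a\cap\mathfrak a'$. Both quotients then have generic length $\ell$. The sheaf $\mathfrak a/\mathfrak p$ is an iterated extension of quotients of $\mathfrak a/t\mathfrak a$. The sheaf $\mathfrak a'/\mathfrak p\subset t^{-N}\mathfrak a/\mathfrak a$ is an iterated extension of subsheaves of $\mathfrak a/t\mathfrak a$.

In case 2, the bundle $\mathfrak a/t\mathfrak a$ is semistable of degree zero [RR]. Hence $\chi(\mathfrak a/\mathfrak p)\ge(1-g)\ell\ge\chi(\mathfrak a'/\mathfrak p)$. In case 3, the two quotients are $\mathcal Hom(L,\bar V/L)$ and its dual. ∎

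## 2. Arcs, counts of modifications and square-integrability

In this section, we prove Theorem 1. We first bound the poles of $\beta$ by a count of parameters on arc spaces, in the spirit of [ELM]. We then compute that count with the Riemann–Roch formula.

### 2.1. The generic arc along a divisor

Fix $p\ge1$; values $p>1$ are only needed in Section 4. Let $I_p$ be the $p$-th fibre power of $I$ over $S$. It carries the volume form $\beta_p=\eta\wedge\eta'_1\wedge\dots\wedge\eta'_p$ and functions $\theta_1,\dots,\theta_p$.

By Nagata and Hironaka, $I_p$ is a dense open subset of a smooth variety $Y$, proper over $S\times(S')^p$, whose boundary $Y\setminus I_p$ has simple normal crossings. For a boundary component $D$, set
$$A(D)=\operatorname{ord}_D\beta_p+1,\qquad w_i(D)=\operatorname{ord}_D\theta_i.$$
Let $\kappa$ be real. In local coordinates on $Y(F)$, the measure $|\theta_1\cdots\theta_p|^\kappa|\beta_p|$ is monomial. It is therefore finite above compact subsets of $(S\times(S')^p)(F)$, provided that
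$$A(D)+\kappa\sum_iw_i(D)>0\quad\text{for all }D.\tag{2.1}$$

Fix $D$, and étale coordinates $u_1,\dots,u_n$ at its generic point with $D=\{u_1=0\}$. Let $K$ be an algebraic closure of the field obtained from $F(D)$ by adjoining indeterminates $u_{i,j}$, $j\ge1$. The *generic arc* $\gamma:\operatorname{Spec}K[[t]]\to Y$ is centred at the generic point of $D$ and given by
$$u_i\mapsto u_i|_D+\sum_{j\ge1}u_{i,j}t^j.$$

This arc gives a bundle $\mathcal E$, pulled back from $S$, and modifications $\mathcal E'_1,\dots,\mathcal E'_p$ of weights $w_i(D)$. They are not all trivial. Otherwise $\gamma|_{K((t))}$ would extend to an arc in $I_p$, which is impossible since $Y$ is separated.

An $F$-derivation $\partial$ of $K$ defines a ring homomorphism $K\to K[\varepsilon]$, $a\mapsto a+\varepsilon\partial a$, and hence a first-order deformation of $\gamma$. The values of $\partial$ on the transcendence basis $\{u_i|_D\}_{i\ge2}\cup\{u_{i,j}\}$ are arbitrary. We thus obtain an isomorphism of $K$-vector spaces
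$$\operatorname{Der}_F(K)\simeq\Lambda:=\gamma^*T_Y(-\log D).$$

Let $K_0\subset K$ be the smallest algebraically closed subfield containing $F$ over which the image of $\gamma$ in $S$ is defined. We introduce two counts:

- $c$ is the $K$-dimension of the cokernel of $\Lambda\to\gamma^*T_S$. It counts the conditions imposed on the arc in $S$.
- $e_i$ is the least transcendence degree over $K_0$ of a field of definition of the section $s_i$ attached to $\mathcal E'_i$. It counts the parameters of the modification.

**Lemma 2.1.1.** *We have $A(D)\ge c-\sum_ie_i$.*

*Proof.* The number $A(D)$ is the valuation of $\beta_p$ on a $K[[t]]$-basis of $\Lambda$. Let $\Lambda_1$ and $\Lambda_2$ be the image and the kernel of $\Lambda\to\gamma^*T_S$. Since $I_p\to S$ is smooth, $\Lambda_1$ has finite colength, and $\eta$ has valuation $c$ on a basis of $\Lambda_1$.

The kernel $\Lambda_2=\operatorname{Der}_{K_0}(K)$ is a lattice in the relative tangent space of $I_p/S$ over $K((t))$. A second lattice in that space is $\Lambda'=\bigoplus_i\gamma_i^*T_{\pi'}$, where $\gamma_i$ is the $i$-th arc in $S'$. The form $\eta'_1\wedge\dots\wedge\eta'_p$ has valuation zero on a basis of $\Lambda'$. It suffices to show that $\Lambda_2\cap\Lambda'$ has codimension at most $\sum e_i$ in $\Lambda_2$.

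Choose a common field of definition $K_1\supset K_0$ of the $s_i$, of transcendence degree at most $\sum e_i$. Let $\partial\in\operatorname{Der}_{K_1}(K)$. Then $\partial$ deforms neither the arc in $S$ nor the $s_i$. Hence it deforms each $\mathcal E'_i$ to the constant modification.

This means that the trivialisation of the deformation of $\mathcal E_i'$ over $K((t))$, given by the isomorphism with $\mathcal E$, extends over $K[[t]]$. A deformation of $\gamma_i$ with such a trivialisation is an element of $\gamma_i^*T_{\pi'}$. So $\operatorname{Der}_{K_1}(K)\subset\Lambda'$, and this subspace of $\Lambda_2$ has codimension at most $\sum e_i$. ∎

### 2.2. Proof of Theorem 1

We now take $p=1$ and drop the index $i$.

**Proposition 2.2.1.** *For every boundary component $D$,*
$$A(D)+\tfrac12w(D)\ge(g-1)\ell>0.$$

*Proof.* The modification is non-trivial, so $\ell>0$. Let $Z_{\mathcal E}\to X_K$ be the bundle with fibre $Z$ associated to $\mathcal E$. It depends only on $\mathcal E$ modulo $t^N$, and it is defined over $K_0$. By properness, $s$ lifts to a section $\tilde s$ of $Z_{\mathcal E}$. Let $\mathcal N$ be the normal bundle of $\tilde s$, which has rank $\ell$.

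The space of sections of $Z_{\mathcal E}$ has tangent space $H^0(\mathcal N)$ at $\tilde s$. Therefore
$$e\le h^0(\mathcal N).$$

Next, consider the composition
$$\gamma^*T_S\to H^1(X_{K[[t]]},\mathfrak a)\to H^1(X_K,\mathfrak a/t^N\mathfrak a)\to H^1(X_K,\mathcal N).$$
The first map is onto because $\pi$ is smooth. The second is onto because $H^1$ is right exact on a curve. The third comes from the infinitesimal action $\mathfrak a/t^N\mathfrak a\to\mathcal N$. This action has finite-length cokernel, since $\tilde s$ lies generically in the open orbit. So the third map is onto as well.

The image of a tangent vector is the obstruction to extending $\tilde s$ to the corresponding deformation of $Z_{\mathcal E}$. If the vector comes from $\partial\in\operatorname{Der}_F(K)$, then the base change of $\tilde s$ along $K\to K[\varepsilon]$ is such an extension. So the composition kills the image of $\Lambda$, and
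$$c\ge h^1(\mathcal N).$$

Lemma 2.1.1 and the Riemann–Roch formula now give
$$A(D)\ge-\chi(\mathcal N)=(g-1)\ell-\deg\mathcal N.$$
By Lemmas 1.2.1 and 1.3.1, we have $-2\deg\mathcal N\ge\deg s^*\mathcal D=-w(D)$. ∎

Combining this with (2.1) and Lemma 1.3.1(2), we obtain the following.

**Corollary 2.2.2.** *The measure $|\theta|^{1/2}|\beta|$ is finite above every compact subset of $(S\times S')(F)$. If $S$ maps to $\mathfrak M^{\rm st}$, the same holds for $|\theta|^\kappa|\beta|$, for all $\kappa\ge1/2$.*

Theorem 1 follows from the first assertion and (1.2), since any half-density on a chart is dominated by a non-negative one.

## 3. Orbital integrals at very stable bundles

In this section, we prove Theorem 2 and Proposition 3. Corollary 2.2.2 only gives convergence almost everywhere. To reach every very stable bundle, we construct vector fields which identify neighbouring fibres of $I\to S$, including their boundary.

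### 3.1. A locally trivial compactification

Assume that $S$ is étale over $\mathfrak M^{\rm vs}$, with étale coordinates $y_i$ and $\eta=\bigwedge_i dy_i$. We treat the connected components of $I$ one at a time, and keep the notation $I$.

We compactify by taking limits of graphs of isomorphisms. This is modelled on the wonderful compactification [DP], and is close to the Drinfeld–Lafforgue–Vinberg compactification studied in [Sch].

**Proposition 3.1.1.** *The variety $I$ is dense and open in a normal variety $\bar I$, projective over $S\times S'$, with the following property. Each point of $\bar I(F)$ has an affine neighbourhood carrying a function $h$ and vector fields $\partial_i$ such that:*

1. *the boundary is $\{h=0\}$, and $\partial_iy_j=\delta_{ij}$;*
2. *the functions $\partial_ih/h$, $\partial_i\theta/\theta$ and $\mathcal L_{\partial_i}\beta/\beta$ are regular, where $\mathcal L$ is the Lie derivative.*

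*Proof.* **The compactification.** Let $r=\dim G$, and let $\mathfrak a,\mathfrak a'$ be the two adjoint bundles on $X\times S\times S'$. Put $\mathcal W=\bigwedge^r(\mathfrak a\oplus\mathfrak a')$. Let $P\to S\times S'$ be the projective scheme of lines in $H^0(X,\mathcal W)$, with tautological section $\tau$. The component $\tau_0$ of $\tau$ in $\bigwedge^r\mathfrak a=\mathcal O$ is constant along $X$, so it is a section of $\mathcal O_P(1)$.

An isomorphism of $G$-bundles has a graph in $\mathfrak a\oplus\mathfrak a'$. The top exterior power of the graph defines a map $I\to\{\tau_0\ne0\}\subset P$. This map is finite, and étale onto its image. Indeed, $I$ is finite étale over its analogue for the adjoint group, and the latter is embedded as a closed subscheme because $G_{\rm ad}$ is closed in $\operatorname{End}\mathfrak g$.

Let $P'$ be the reduced closure of the image, and let $\bar I$ be its normalisation in $I$. Then $I$ is the locus $\{\tau_0\ne0\}$ in $\bar I$.

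On the open subset of $X\times P'$ where $\tau\ne0$, the vector $\tau$ is decomposable and defines a subbundle $\mathfrak l\subset\mathfrak a\oplus\mathfrak a'$ of rank $r$. The following properties hold for graphs, hence for $\mathfrak l$ by density:

- (a) $\mathfrak l$ annihilates $\tau$ under the adjoint action;
- (b) $\mathfrak l$ is Lagrangian for the difference of the two Killing forms;
- (c) if $(a,a')\in\mathfrak l$, then $\operatorname{ad}a$ and $\operatorname{ad}a'$ have the same characteristic polynomial.

**Vector fields on $P'$.** Let $b\in P'(F)$, and let $\operatorname{Spec}R$ be an affine neighbourhood of $b$ on which $\mathcal O(1)$ is trivialised. Put $h=\tau_0\in R$. Let $\mathfrak k\subset\mathfrak a\oplus\mathfrak a'$ be the annihilator of $\tau$, a coherent sheaf on $X_R$.

Represent a class in $H^1(X_R,\mathfrak k)$ by a Čech cocycle, and use it to reglue the two $G$-bundles over $R[\varepsilon]$. The section $\tau$ extends to the deformed bundles. Since the charts are smooth, the deformation lifts to $S\times S'$. We obtain a map $\operatorname{Spec}R[\varepsilon]\to P$ extending the inclusion of $\operatorname{Spec}R$.

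Over $I$, the annihilator of $\tau$ is the graph. The isomorphism of $G$-bundles therefore extends too, and the map is tangent to the image of $I$. As $R$ is a domain, the map factors through $P'$. It thus defines a derivation $\partial$ of $R$.

The component $\tau_0$ does not change in the deformation, while the trivialisation of $\mathcal O(1)$ changes by a unit. Hence $\partial h\in hR$.

The projection of $\partial$ to $S$ at $b$ is computed by the map
$$H^1(X_R,\mathfrak k)\otimes_RF=H^1(X,\mathfrak k\otimes_RF)\longrightarrow H^1(X,\mathfrak a_b).$$
We claim that this map is onto. By Serre duality, a linear form vanishing on its image is a Higgs field $\xi$ orthogonal to the image of $\mathfrak k\otimes_RF$ in $\mathfrak a_b$.

On the dense open subset of $X$ where $\tau_b\ne0$, property (a) shows that $(\xi,0)$ is orthogonal to $\mathfrak l$. By (b), it takes values in $\mathfrak l$. By (c), the field $\xi$ is nilpotent. Since the bundle is very stable, $\xi=0$, which proves the claim.

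After shrinking $\operatorname{Spec}R$ and taking linear combinations, we get derivations with $\partial_iy_j=\delta_{ij}$ and $\partial_ih\in hR$.

**Vector fields on $\bar I$.** By Seidenberg's theorem [Sei], derivations in characteristic zero preserve the normalisation of $R$. There the $\partial_i$ are logarithmic along the components of $\{h=0\}$, because $\partial_ih/h$ is regular.

A logarithmic derivation of a discrete valuation ring of residue characteristic zero extends to a logarithmic derivation of any finite extension. So the $\partial_i$ are regular on $I$ and logarithmic at the generic points of $\bar I\setminus I$. It follows that the $\partial_i$ and the functions in 2 are regular in codimension one. By normality, they are regular. ∎

### 3.2. Proof of Theorem 2

We use (1.1) near a point $y\in S(F)$. Since $\bar I$ is projective over $S\times S'$, a partition of unity reduces us to a smooth function $f'$ supported near one point $z\in\bar I_y(F)$.

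Embed the neighbourhood given by Proposition 3.1.1 in an affine space, and extend the $\partial_i$ to polynomial vector fields. As $F$ has characteristic zero, these have local analytic flows $\Phi^i_{a_i}$. The flows preserve $\bar I(F)$ and $I(F)$, and their composition $\Phi_a$ translates the coordinates on $S$ by $a=(a_i)$.

The map $(z',a)\mapsto\Phi_a(z')$ therefore identifies a neighbourhood of $z$ with a product $U\times\Delta$. Here $U$ is open in $\bar I_y(F)$ and $\Delta$ is a polydisc.

By Proposition 3.1.1(2), the ratios $\Phi_a^*\theta/\theta$ and $\Phi_a^*\beta/\beta$ are obtained by solving linear differential equations with polynomial coefficients along the flows. They are thus restrictions of invertible analytic functions on the ambient space.

Let $\mu=|\theta|^\kappa|\beta/\eta|$, a measure on $U\cap I(F)$. Up to a bounded invertible factor, $|\theta|^\kappa|\beta|$ is the product of $\mu$ and the Haar measure on $\Delta$. By Corollary 2.2.2, the measure $\mu$ has finite total variation, after shrinking $U$.

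The integral (1.1) at $y+a$ now reads
$$\int_{U\cap I(F)}\psi(z',a)\,d\mu(z'),$$
where $\psi$ is the restriction of a smooth, compactly supported function on the ambient space. This integral converges absolutely and is smooth in $a$. ∎

### 3.3. Proof of Proposition 3

As suggested in [BK], we use the automorphisms of very unstable bundles, following Drinfeld and Gaitsgory [DG].

Choose a quasi-compact open substack $\mathfrak U_0$ containing all bundles whose Harder–Narasimhan type $\nu$ satisfies $\langle\alpha,\nu\rangle\le2g-2$ for every simple root $\alpha$. Let $[S/\mathrm{GL}_N]\supset\mathfrak U_0$ be a quasi-compact open substack. Put $H=\mathrm{GL}_N(F)$, and let $C\subset S$ be the complement of the preimage of $\mathfrak U_0$.

Write $\mathcal S(C)$ for the space of locally constant, compactly supported sections of $|\omega|^\kappa$ on $C(F)$. Write $H_*$ for the derived functors of coinvariants on smooth representations [Bla]. By the long exact sequence, it suffices to prove that $H_*(H,\mathcal S(C))=0$.

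**Reduction to one orbit.** By Rosenlicht's theorem, $C$ has a finite invariant stratification whose strata have geometric quotients. We may treat the strata separately. For a stratum with quotient $B$, the homology is the space of compactly supported sections of a sheaf on $B(F)$. Its stalks are the homologies of the fibres, because homology commutes with filtered colimits. Each fibre is a disjoint union of open $H$-orbits.

So consider the orbit of a bundle $E\notin\mathfrak U_0$. By Shapiro's lemma, its homology is $H_*(\operatorname{Aut}E,\zeta)$. The character $\zeta$ is the product of $|\omega_E|^{\pm\kappa}$ and $|\det H^0(\operatorname{ad}E)|^{\pm1}$. The signs will not matter.

**Vanishing for one orbit.** Choose a simple root with $\langle\alpha,\nu\rangle>2g-2$, and let $MU$ be the corresponding maximal parabolic subgroup. The canonical reduction of $E$ induces an $M$-bundle $E_M$. Choose a central cocharacter of $M$ with positive weights on $\operatorname{Lie}U$. It grades $\mathfrak g_{E_M}=\bigoplus_j\mathfrak a_j$.

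For $j>0$, all slopes of $\mathfrak a_j$ exceed $2g-2$. Hence $H^1(\mathfrak a_j)=0$ and $H^0(\mathfrak a_{-j})=0$. It follows that $E$ is induced from $E_M$, and that
$$\operatorname{Aut}E=H^0(X,U_{E_M})\rtimes\operatorname{Aut}E_M.$$
The first factor is a union of compact subgroups, on which $\zeta$ is trivial. The homology therefore equals $H_*(\operatorname{Aut}E_M,\zeta)$.

Our cocharacter is central in $\operatorname{Aut}E_M$. It acts on $\omega_E$ and on $\det H^0(\operatorname{ad}E)$ with respective weights
$$w=2\sum_{j>0}j\deg\mathfrak a_j,\qquad v=\sum_{j>0}j\big(\deg\mathfrak a_j-(g-1)\operatorname{rk}\mathfrak a_j\big).$$
Since $0\le v<w/2\le w\operatorname{Re}\kappa$, the character $\zeta$ is non-trivial on the centre. Central elements act trivially on homology, so the homology vanishes. ∎

## 4. Orbital integrals at stable bundles

In this section, we prove Theorems 4 and 5. At a stable bundle, modifications can move in families of more than the expected dimension. Both proofs compare this dimension with the weight.

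### 4.1. Counting modifications in rank two

Let $G$ be $\mathrm{SL}_2$ or $\mathrm{PGL}_2$, and let $S$ be étale over $\mathfrak M^{\rm st}$. For a rank two bundle $V$, let $Q_d(V)$ be the scheme of line subbundles $L$ such that $N_L=\mathcal Hom(L,V/L)$ has degree $d$. Its tangent space at $L$ is $H^0(N_L)$.

For $d\ge1$, the Riemann–Roch and Clifford theorems give $h^0(N_L)\le d$. Equality requires either $d=1$, or $d=2$ and $N_L$ the hyperelliptic bundle.

**Lemma 4.1.1.** *Let $V$ be stable, over an algebraically closed field, and let $d\in\{1,2\}$. Then $\dim Q_d(V)<d$.*

*Proof.* It suffices to show that only finitely many $L$ satisfy $h^0(N_L)=d$. By stability, a non-zero map $L\to V$ vanishes nowhere. Two independent maps would then give $L\oplus L\simeq V$, which is impossible. So the subbundle $L$ is determined by its isomorphism class.

If $d=2$, then $\det V\otimes L^{-2}$ is the hyperelliptic bundle. This leaves finitely many $L$.

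If $d=1$, fix one such $L$, with $N_L=\mathcal O(x)$. Another such subbundle $L'$ maps non-trivially to $V/L=L(x)$, so $L'\simeq L(x-x')$ for some point $x'$. Then $N_{L'}=\mathcal O(2x'-x)$ has a section. This forces $x'=x$ or $h^0(\mathcal O(2x'))=2$, which leaves finitely many $x'$. ∎

**Proposition 4.1.2.** *There is $\epsilon>0$, depending only on $S$ and $S'$, such that every non-trivial modification arising in Section 2.1 satisfies $w>0$ and $e\le(1-\epsilon)w/2$.*

*Proof.* **A chain of elementary modifications.** As $K_0$ and $K$ are algebraically closed, the adjoint-group bundles lift to rank two bundles. After twisting, we may represent the modification as $V'\subset V$ with $V'\not\subset tV$, where $V$ is defined over $K_0[[t]]$.

The double duals $V_i$ of $V'+t^iV$ form a chain $V=V_0\supset\dots\supset V_\ell=V'$. Each $V_i$ is the preimage of a line subbundle $L_i\subset V_{i-1}/tV_{i-1}$. Let $M_i$ be the quotient line bundle, and put $d_i=\deg N_{L_i}$. By Lemma 1.3.1(3), we have $w=2\sum d_i$.

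There are exact sequences $0\to M_i\to V_i/tV_i\to L_i\to0$. Since $V/V'$ is generically cyclic, the map $L_{i+1}\to L_i$ is non-zero. If $D_i$ is its divisor, then $d_{i+1}=d_i+2\deg D_i$.

Stability gives $d_1\ge1$, so $w>0$. The special fibre of $V'$ contains $M_\ell$ and belongs to the bounded family $S'$. Hence $d_\ell\le d_{\max}$ for a constant $d_{\max}$.

**Steps of degree at least three.** When $d_i\ge3$, choosing $L_i$ increases the transcendence degree by at most
$$h^0(N_{L_i})\le d_i-1\le(1-1/d_{\max})\,d_i.$$

**Steps of degree one or two.** The other steps form an initial segment $1\le i\le j$, which we may assume non-empty. On it, $d_i=d\in\{1,2\}$ is constant and $D_i=0$ for $i<j$. Thus $V/V_j$ is a line bundle on $X_{K[t]/(t^j)}$. So $V_j$ is given by a $K[t]/(t^j)$-point of the relative scheme $Q_d\to S$, lying above our arc. We bound the dimension of the space of such jets.

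The geometric fibres of $Q_d\to S$ have embedding dimension at most $d$. By Lemma 4.1.1, their dimension is less than $d$. So each completed local ring of a fibre is a quotient of a power series ring in $d$ variables by a non-zero ideal.

This ideal contains an element of order at most $m$, for some uniform $m$. Indeed, the loci in $Q_d$ where all equations have order greater than $m$ are closed, decrease with $m$ and have empty intersection.

By Weierstrass preparation, the jets with a given centre therefore embed among the solutions $z\in(tK_0[t]/(t^j))^d$ of one equation which is monic of degree at most $m$ in $z_d$. Fix $z_1,\dots,z_{d-1}$. Then $z_d$ agrees with one of the roots up to valuation at least $j/m$, so it depends on at most $j-j/m$ parameters. Letting the centre vary as well, we obtain the bound
$$(d-1)+(d-1)(j-1)+j-j/m=dj-j/m.$$

The proposition follows, with $\epsilon=\min(1/d_{\max},1/(2m))$. ∎

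### 4.2. Proof of Theorem 4

Fix $\kappa_1$ with $(1-\epsilon)/2<\kappa_1<1/2$. Let $f'$ be as in (1.1). Choose a smooth, compactly supported $f^+\ge0$ on $S'(F)$ which equals $1$ near the support of $f'$, and set
$$\Psi(y)=\int_{I_y(F)}f^+\,|\theta|^{\kappa_1}|\beta/\eta|.$$
By Lemma 2.1.1 and Proposition 4.1.2, condition (2.1) holds at $\kappa_1$ for every $p$. The integral of $\Psi^p$ is an integral over $I_p(F)$. Hence $\Psi$ is locally in $L^p$ for every $p<\infty$.

From now on, we work above a compact subset of $S(F)$. For small $\delta>0$, let $\Psi_\delta(y)$ be the integral of $|f'||\theta|^{\operatorname{Re}\kappa}|\beta/\eta|$ over the part of $I_y(F)$ where $\delta/2<|\theta|\le\delta$.

By Proposition 4.1.2, the function $\theta$ vanishes along the whole boundary of $Y$. So on this region, each regular function on $I$ is bounded by a fixed power of $\delta^{-1}$.

Embed $I$ in an affine space, and lift the fields $\partial/\partial y_i$ to polynomial vector fields tangent to $I$. By the preceding bound and Cauchy's estimates, there is an exponent $M$ with the following properties, for all small $\delta$ and $|a|\le\delta^M$:

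- the composite flow $\Phi_a$ is defined on our region;
- it carries the part above the support of $f'$ into $\{f^+=1\}$;
- it changes $|\theta|$ and $|\beta|$ by factors between $1/2$ and $2$.

Consequently,
$$\Psi_\delta(y)\le C\,\delta^{\operatorname{Re}\kappa-\kappa_1}\,\Psi(y+a)\qquad(|a|\le\delta^M).$$
Averaging over $a$ and applying Hölder's inequality, we get
$$\Psi_\delta(y)\le C_p\,\delta^{\operatorname{Re}\kappa-\kappa_1-M\dim S/p}.$$

The exponent is positive for large $p$. Summing over dyadic values of $\delta$, we see that the contribution of $\{|\theta|\le\delta\}$ to (1.1) converges absolutely and tends to zero uniformly in $y$.

If we remove this region with a continuous cut-off, the integrand has compact support in $I(F)$. Its fibre integral is continuous, since $I\to S$ is smooth. So (1.1) is a uniform limit of continuous functions. ∎

### 4.3. Failure of continuity in higher rank

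We now prove Theorem 5. Let $G=\mathrm{PGL}_n$ and $x\in X(F)$. The bundles in the next lemma are familiar from Brill–Noether theory in small slopes [BGN].

**Lemma 4.3.1.** *If $1\le k\le n-(n-1)/g$, there is a stable bundle $V$ over $F$, of rank $n$ and degree $1$, with a subbundle $\mathcal O^{\oplus k}$.*

*Proof.* For $n=1$ the assertion about the subbundle is not needed, and $\mathcal O(x)$ provides a stable bundle of degree $1$. So let $n\ge2$. By induction, there is a stable bundle $W$ of rank $n-k$ and degree $1$. We have $h^1(W^\vee)=1+(n-k)(g-1)\ge k$. Let $0\to\mathcal O^{\oplus k}\to V\to W\to0$ be the extension given by $k$ independent classes.

A destabilising proper subbundle $V_1\subset V$ has degree at least $1$. Subsheaves of $\mathcal O^{\oplus k}$ and proper subsheaves of $W$ have non-positive degree. So $V_1$ surjects onto $W$, with kernel a proper constant subbundle of $\mathcal O^{\oplus k}$. This contradicts the independence of the classes. ∎

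We only use the lemma for $n\ge3$.

*Proof of Theorem 5.* We construct $\varphi\ge0$ with $\iota_\kappa\varphi(V)=+\infty$. This suffices. Indeed, (1.1) is lower semicontinuous for non-negative integrands, because $I\to S$ is smooth. Moreover, very stable bundles are dense in $S(F)$.

**A family of degenerations.** Let $b_1,\dots,b_k$ be the standard sections of $\mathcal O^{\oplus k}\subset V$. Complete their values at $x$ to a basis $b_1,\dots,b_n$ of $V_x$. For $v\in\mathbb A^{k-1}$, let $L_v\subset V$ be the line subbundle spanned by $b_1+\sum_{i=2}^kv_ib_i$. On $X\times\mathbb A^{k-1}\times\mathbb A^1$, define
$$\mathcal V=\ker\big(V\to(V/L_v)|_{t=0}\big).$$
At $x$, this vector bundle has the frame $(b_1+\sum v_ib_i,\ tb_2,\dots,tb_n)$.

Choose an open substack $[S'/\mathrm{GL}_N]$ containing this family, and a point $z_0\in S'(F)$ above $V$. Lift the family to points $z(v,t)\in S'(F)$, for $(v,t)$ in a small compact polydisc $\Delta$. For $t\ne0$, the identification $\mathcal V_{v,t}=V$ gives an element $\gamma(v,t)\in\mathrm{GL}_N(F)$ with $z(v,t)=\gamma(v,t)z_0$.

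Let $\Omega$ be a compact neighbourhood of $1$ in $\mathrm{GL}_N(F)$. Choose $\varphi\ge0$ positive on $\Omega\cdot z(\Delta)$. We have
$$\iota_\kappa\varphi(V)=\int_{\mathrm{GL}_N(F)}(\gamma^{-1}\varphi)(z_0)\,d\gamma.$$
Since $\mathcal Hom(L_v,V/L_v)$ has degree $1$, our modifications have weight $2$ by Lemma 1.3.1(3). The integrand is therefore at least $c|t|^{2\kappa}$ on $\Omega\gamma(v,t)$, for a constant $c>0$. All these sets have the same Haar measure.

**Disjointness.** Suppose that $\Omega\gamma(v,t)$ meets $\Omega\gamma(v',t')$. Then the identification $\mathcal V_{v',t'}=\mathcal V_{v,t}$ is induced by an element of the compact set $\Omega^{-1}\Omega$. Its matrix at $x$ thus lies in a fixed compact subset of $\mathrm{PGL}_n(F)$. In our frames, this matrix is
$$\begin{pmatrix}1&0\\(v'-v)/t&(t'/t)\,\mathrm{Id}\end{pmatrix},$$
where $v'-v$ is padded with zeros. Hence, for a constant $C$,
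$$C^{-1}\le|t'/t|\le C,\qquad|v'-v|\le C|t|.$$

Take $t=t_0^j$ for $j\ge1$, where $|t_0|<1/C$ is small. For each $j$, we can choose at least a constant multiple of $|t_0|^{-j(k-1)}$ values of $v$ at mutual distances greater than $C|t_0|^j$. The corresponding sets $\Omega\gamma(v,t)$ are pairwise disjoint. Since $2\kappa\le k-1$, we conclude that
$$\iota_\kappa\varphi(V)\ge c'\sum_{j\ge1}|t_0|^{j(2\kappa-k+1)}=+\infty.$$

Finally, $g\ge2$ gives $k\ge\lfloor(n+1)/2\rfloor$, which yields the last assertion of the theorem. ∎
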